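\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\Prune}{\operatorname{Prune}}
\newcommand{\Sq}{\operatorname{Square}}
\newcommand{\Move}{\mathsf{Move}}
\newcommand{\Read}{\mathsf{Read}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}

\title{Directed Reachability below Savitch's Bound for Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the deterministic space complexity of directed $s$-$t$ reachability in graphs without large clique minors. For directed graphs on $n$ vertices whose underlying undirected graph has no $K_h$ minor, we prove the following.
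\begin{itemize}
\item For every fixed $h$, reachability is decidable in space $O(\log^{3/2}n\sqrt{\log\log n})$. This lowers the exponent in Savitch's $O(\log^2 n)$ bound on every proper minor-closed class.
\item For arbitrary $h$, the space grows by an additive $O(\log n\log h)$. It is therefore $o(\log^2 n)$ whenever $h=n^{o(1)}$. For $h=n^{\varepsilon}$ the problem is NL-complete.
\end{itemize}
The algorithm is not given $h$, an embedding or a decomposition. The graph may have cycles, unbounded degree and exponentially many paths. For fixed $h$ the running time is $n^{O(\sqrt{\log n\log\log n})}$, so we do not obtain an SC algorithm.
\end{abstract}

\tableofcontents

\section{Introduction}

The directed reachability problem asks whether a directed graph on $n$ vertices has a path from a vertex $s$ to a vertex $t$. It is complete for NL. Savitch \cite{Sav70} solved it in space $O(\log^2 n)$ and time $n^{O(\log n)}$. It remains open whether space $o(\log^2 n)$ suffices. It is also open whether the problem is in SC, the class of languages decidable in polynomial time and polylogarithmic space simultaneously. The best polynomial-time algorithm uses space $n/2^{\Theta(\sqrt{\log n})}$ \cite{BBRS98}.

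For randomized logspace both questions have positive answers \cite{Nis94,SZ99}, and a recent preprint of OpenAI \cite{Ope26} announces $\mathrm{L}=\mathrm{BPL}$. Cheng and Wu \cite{CW26}, whose work is our starting point, treat reachability as the derandomization problem in which the acceptance probability may be arbitrarily small. They place it in SC for regular read-once branching programs of length $n$ and width $2^{O(\sqrt{\log n})}$. This raises the question of what structure makes reachability easier when neither the width nor the number of paths is restricted. We consider excluded minors.

\begin{definition}[Minor-free graphs]
An undirected graph has a $K_h$ minor if it contains $h$ disjoint connected subgraphs, every two of which are joined by an edge. A directed graph is \emph{$K_h$-minor-free} if its underlying undirected graph has no $K_h$ minor.
\end{definition}

Every proper minor-closed class is $K_h$-minor-free for some $h$. Graphs of genus $g\ge1$ exclude $K_h$ for some $h=O(\sqrt g)$, and branching programs of width $w$ exclude $K_{2w+1}$.

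Savitch's bound has been improved for several other kinds of graphs. For undirected graphs, Nisan, Szemer\'edi and Wigderson \cite{NSW92} obtained space $O(\log^{3/2}n)$ and Reingold \cite{Rei08} obtained $O(\log n)$. Improvements are also known for unique paths from the source \cite{AL98}, for bounded treewidth \cite{EJT10}, and for acyclic graphs with few sources embedded in a surface of small genus \cite{SV12}. Reachability in graphs of bounded genus and in $K_5$-minor-free graphs reduces to the planar case \cite{KV10,TW09}, which is in unambiguous logspace \cite{BTV09}. For an arbitrary fixed excluded minor, a polynomial-time algorithm with space $\widetilde O(n^{2/3})$ is known when a suitable decomposition is given \cite{CPT14}. For this general case we know of no earlier deterministic space bound below Savitch's.

\subsection{Our Results}

\paragraph{Reachability in minor-free graphs.}
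We give one algorithm that is correct on all directed graphs. Its space depends on the largest clique minor.

\begin{theorem}[Reachability in minor-free graphs]
\label{thm:main}
There is a deterministic algorithm that, given a directed graph $G$ on $n$ vertices and two vertices $s,t$, decides whether $t$ is reachable from $s$. If $G$ is $K_h$-minor-free, the algorithm uses space
\[
O\!\left(\log^{3/2}n\,\sqrt{\log\log n}+\log n\log h\right).
\]
The hidden constant is absolute, and $h$ is not part of the input.
\end{theorem}

\begin{corollary}
\label{cor:main}
Directed reachability is decidable in space $O(\log^{3/2}n\sqrt{\log\log n})$ on every proper minor-closed class, and on graphs of genus $2^{O(\sqrt{\log n})}$. It is decidable in space $o(\log^2n)$ on $K_{h}$-minor-free graphs for every $h=n^{o(1)}$.
\end{corollary}

\paragraph{Limits of the result.}
For fixed $\varepsilon>0$, any graph becomes $K_{\lceil n^{\varepsilon}\rceil}$-minor-free after adding polynomially many isolated vertices. Extending the last statement of \cref{cor:main} to $h=n^\varepsilon$ would therefore improve Savitch's theorem for all of NL. We do not achieve this, and we do not reach polynomial time. For fixed $h$, the time bound that follows from \cref{thm:main} is $n^{O(\sqrt{\log n\log\log n})}$.

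\subsection{Technical Overview}

\paragraph{Shrinking the graph in stages.}
The outer structure and the balance of parameters follow \cite{NSW92}. Each stage shrinks the vertex set by a factor $R$ and adds $O(\log n\log\log n+\log^2R)$ bits of space. There are about $\log n/\log R$ stages. Their edges are shortcuts, so the intermediate graphs need not be minor-free. In the analysis, each shortcut keeps a witness walk in $G$, and the excluded minor is applied only to these walks.

\paragraph{Many walks force a hub.}
Consider many walks with distinct pairs of endpoints in a small vertex set. Lee's separator theorem \cite{Lee17} implies that a dense subfamily meets one common walk $Q$. As in Thorup's reachability oracle \cite{Tho04}, we look at the earliest point where each source enters $Q$. This gives a single vertex, a \emph{hub}, through which many of the pairs can be rerouted. We pass hubs to the next stage and discard the pairs they serve.

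\paragraph{A global step.}
Each stage begins by choosing hubs until the remaining shortcuts have degree $\poly(R)$. Any vertex of $G$ may be chosen, even one that an earlier stage discarded. This is a covering problem, which we solve by iterated reweighting in the spirit of parallel set cover \cite{BRS94}. A direct implementation pays $\log n$ bits per round. We order the computation so that the costs telescope, an accounting also used in \cite{ChW24,Ope26}.

\paragraph{A local step.}
We then double the length of the shortcuts $2\log R$ times, pruning after each doubling to restore the degree. Thanks to the global step, an excess of shortcuts shows up as local congestion. As in \cite{Rei08}, all levels share one vertex register, moved by reversible steps. Pruning also needs a global test on two vertices. We run it with the catalytic interpolation of Cook and Mertz \cite{CM24}, so neither vertex has to be stored. A shared vertex register is combined with a catalytic equality test in \cite{Ope26}. Each doubling adds only $O(\log R)$ bits.

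\section{Preliminaries}

Logarithms are to base two. We fix the input graph $G$ with vertex set $V=[n]$, and an integer $h\le n+1$ such that $G$ is $K_h$-minor-free. We assume that $n$ exceeds a large absolute constant. The \emph{source} and \emph{sink} of a walk are its first and last vertices. Two walks \emph{meet} if they share a vertex.

Sets and relations are accessed through membership queries, and to compute one means to answer such queries. The space used by an oracle is not counted. When an oracle is replaced by an algorithm, the two space bounds add.

For a relation $E\subseteq V\times V$, let $E^k$ be its $k$-fold composition. For $Z\subseteq V$, let $E[Z]=E\cap(Z\times Z)$, viewed as a directed graph on $Z$. The \emph{degree} of a relation is the maximum of all its indegrees and outdegrees.

\begin{definition}[Hereditary relation]
A relation $E\subseteq V\times V$ is \emph{hereditary} if it is reflexive and every $(x,y)\in E$ has a \emph{witness}. This is a walk in $G$ from $x$ to $y$ such that $(x',y')\in E$ whenever $x'$ occurs on the walk no later than $y'$.
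\end{definition}

The edges of $G$ together with all pairs $(x,x)$ form a hereditary relation. If $E$ is hereditary, then so is $E^k$, by concatenating witnesses. Our algorithm never computes a witness.

We use the following separator theorem. Korhonen and Lokshtanov \cite{KL24} give a separate proof in a more general setting.

\begin{theorem}[Separators in region intersection graphs \cite{Lee17}]
\label{thm:lee}
There is a number $1\le c_h\le h^{O(1)}$ with the following property. Consider $m\ge2$ connected subgraphs of a $K_h$-minor-free undirected graph. If their intersection graph has $e$ edges, then one can delete at most $c_h\sqrt e$ of its vertices so that every remaining component has at most $2m/3$ vertices.
\end{theorem}

We also need a standard hitting set construction, proved in \cref{app:hit}.

\begin{lemma}[Weighted hitting sets]
\label{lem:hit}
Let $m\ge2$, and let $p:[M]\to\mathbb Q_{\ge0}$ have total weight $\Pi$. There are sets $Y_\sigma\subseteq[M]$, indexed by seeds $\sigma$ of $O(\log(mM))$ bits and computable from $p,\sigma$ in space $O(\log(mM))$, with the following property. For every collection of at most $m$ subsets of $[M]$, each of weight at least $1$, some $Y_\sigma$ intersects all of them and has size $O(\Pi\log m)$.
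\end{lemma}

\section{Stars and hubs}

Consider a nonempty family of walks in which no two have both the same source and the same sink. Its \emph{density} is
\[
\frac{\text{number of walks}}{\text{number of distinct sources}+\text{number of distinct sinks}}.
\]
A family of density at least $\delta$ has a \emph{$\delta$-core}: a nonempty subfamily in which every source starts at least $\delta$ walks and every sink ends at least $\delta$ walks. To find one, repeatedly delete the walks of a source or sink that violates this condition. Each deletion removes fewer than $\delta$ walks, so some walks remain.

A \emph{star} is a family of walks in which one member, its \emph{center}, meets every member. The next lemma is our only use of the excluded minor.

\begin{lemma}[Dense stars]
\label{lem:star}
There is $\lambda=(h\log n)^{O(1)}$ such that the following holds. Let $\cW$ be a nonempty family of walks in $G$ with distinct source--sink pairs, all of whose endpoints lie in a set of $N$ vertices. Then $\cW$ contains a star of density at least $|\cW|/(2\lambda N)$.
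\end{lemma}

\begin{proof}
Put $D=\lceil\log_{3/2}n^2\rceil+1$, $\theta=(2c_hD)^{-2}$ and $\lambda=2/\theta$. We process families recursively, starting with $\cW$. Let the current family have $m$ walks. If some member meets at least $\theta m$ members, counting itself, output those members as a star and stop this branch. This always happens when $m=1$. Otherwise the intersection graph has at most $\theta m^2$ edges. By \cref{thm:lee}, delete at most $c_h\sqrt\theta\,m=m/(2D)$ walks and recurse on the components.

Since $|\cW|\le n^2$, there are at most $D$ levels. The families at one level are disjoint, so at most $|\cW|/2$ walks are deleted in total. The others reach a leaf, and each leaf outputs at least a $\theta$ fraction of its walks. Thus the stars contain at least $|\cW|/\lambda$ walks. Walks in different stars do not meet, so the denominators of their densities sum to at most $2N$. The lemma follows by averaging.
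\end{proof}

Let $B$ be a hereditary relation. A vertex $x\in V$ \emph{covers} a pair $(u,v)$ if both $(u,x)$ and $(x,v)$ are in $B^2$. For a relation $U$ and a vertex $z$, define
\[
\Ball_U(z)=\{(u,v)\in U:(z,v)\in U\}.
\]

\begin{lemma}[Existence of a hub]
\label{lem:hub}
Let $|Z|=N$, and let $U\subseteq B[Z]$ be nonempty. There are $z\in Z$ and $x\in V$ such that $x$ covers at least $(|U|/(2\lambda N))^2$ pairs of $\Ball_U(z)$.
\end{lemma}

\begin{proof}
Put $\delta=|U|/(2\lambda N)$. Apply \cref{lem:star} to one witness for each pair in $U$. Let $Q$ be the center of the resulting star, and pass to a $\delta$-core of the star. For each walk in the core, mark one position on $Q$ whose vertex belongs to that walk.

For a source $u$, let $c(u)$ be the earliest mark of a walk starting at $u$. Choose the source $z$ with the largest $c(z)$, and let $x$ be the vertex at position $c(z)$. Every source $u$ enters $Q$ no later than this position, so $(u,x)\in B^2$ by heredity. If the core has a walk from $z$ to $v$, its mark is no earlier than $c(z)$, so $(x,v)\in B^2$. There are at least $\delta$ such sinks $v$, and each ends at least $\delta$ walks of the core. The endpoint pairs of all these walks lie in $\Ball_U(z)$ and are covered by $x$.
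\end{proof}

\section{Partial covers in small space}

The next lemma selects hubs. The number $M$ of candidates contributes only an additive $O(\log M)$ to its space bound, although the algorithm has $d$ rounds.

\begin{lemma}[Partial covers]
\label{lem:cover}
Let $m\ge2$ and $S_1,\ldots,S_M\subseteq U\subseteq[m]$. Let $T,q,d$ be positive integers with $q,d,\log M\le m$. Suppose that every element lies in at most $q^d/4$ of the sets. In space $O(d\log m+\log M)$ one can compute $I\subseteq[M]$ with
\[
|I|=O\!\left(dq\log m\cdot |U|/T\right)
\]
such that every $S_x$ has fewer than $T$ elements outside $\bigcup_{y\in I}S_y$.
\end{lemma}

\begin{proof}
We may assume $T\le m$, since otherwise $I=\varnothing$ works.

\paragraph{The weights.}
For $i=0,\ldots,d$ in turn, define weights and loads by
\[
p_i(x)=q^{-d}\prod_{j<i}\frac{q\,|S_x\cap U_j|}{T},
\qquad
\mu_i(e)=\sum_{x:\,e\in S_x}p_i(x).
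\]
A deterministic procedure described below computes a value $\widetilde\mu_i(e)\in[\mu_i(e),2\mu_i(e)]$. Set
\[
U_i=\{e\in U:\widetilde\mu_i(e)<1\},
\qquad
U^*=U_0\cap\cdots\cap U_d.
\]
Since $\mu_0(e)\le1/4$, we have $U_0=U$. For $i<d$,
\[
\sum_xp_{i+1}(x)=\frac qT\sum_{e\in U_i}\mu_i(e)\le\frac{q|U|}{T}.
\]

\paragraph{Correctness.}
Let $p=2(p_1+\cdots+p_d)$, whose total weight is at most $2dq|U|/T$. Each $e\in U\setminus U^*$ has $\mu_i(e)\ge1/2$ for some $i\ge1$. Hence the sets containing $e$ have $p$-weight at least $1$. Enumerate the seeds in \cref{lem:hit}, and let $I$ be the first smallest $Y_\sigma$ whose sets together contain $U\setminus U^*$. It satisfies the size bound.

Suppose that $|S_x\cap U^*|\ge T$. Then $p_d(x)\ge1$, so no element of $S_x$ is in $U_d$. This is a contradiction, which proves the covering guarantee.

\paragraph{Space analysis.}
For a set $A$ of elements, define
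\[
\nu_0(A)=|\{x:A\subseteq S_x\}|,
\qquad
\nu_{j+1}(A)=\sum_{e_j\in U_j}\nu_j(A\cup\{e_j\}).
\]
Expanding the product in $p_i$ gives $\mu_i(e)=q^{i-d}T^{-i}\nu_i(\{e\})$. We evaluate $\nu_i(\{e\})$ with nested loops. The loop over $e_{i-1}$ is outermost, and the loop over $x$ is innermost.

Each loop over an $e_j$ keeps its partial sum in floating point. Every partial sum and every value of $\nu_0$ is rounded upward with relative error at most $1/(4md)$. The total error factor is at most $(1+1/(4md))^{md+1}\le2$, and this defines $\widetilde\mu_i(e)$. All values are at most $2Mm^d$, so each stored number takes $O(\log m)$ bits.

The test $e_j\in U_j$ is a recursive call. During it, the caller stores only $e,e_{i-1},\ldots,e_j$ and the corresponding partial sums. This is $O((i-j)\log m)$ bits. Along a chain of recursive calls these amounts sum to $O(d\log m)$. The loop over $x$ and the final comparison with $1$ take $O(d\log m+\log M)$ bits, and neither makes a recursive call. So every $U_i$ is computable in the stated space. The weights $p(x)$ and the search over seeds take another $O(d\log m+\log M)$ bits.
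\end{proof}

\section{The global step: reducing the degree}

In this section and the next, we are given a hereditary relation $E$ and a nonempty set $Z\subseteq V$. We fix a power of two $R$ with $\log^2n\le R\le n^{O(1)}$, and write
\[
N=|Z|,\qquad B=E^3,\qquad P=R^{34}.
\]
Covering refers to this relation $B$. The condition $R\ge\lambda$ is needed only to bound the number of hubs, and we state it wherever it is used.

\begin{lemma}[Degree reduction]
\label{lem:global}
In space $O(\log n\log\log n)$ one can compute $X_1\subseteq V$ and a relation $H\subseteq B[Z]$ of degree at most $P$, such that every pair in $B[Z]\setminus H$ is covered by a vertex of $X_1$. If $R\ge\lambda$, then $|X_1|\le N/(3R)$.
\end{lemma}

\begin{proof}
We work in phases, maintaining $U\subseteq B[Z]$ and a bound $\Delta$ on its degree. Initially $U=B[Z]$, $\Delta=n$ and $X_1=\varnothing$. Once $\Delta\le P$, we stop and set $H=U$. Otherwise put $q=\lceil\Delta^{1/17}\rceil\ge R^2$ and perform three steps.

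\paragraph{Listing candidates.}
For $z\in Z$, an element $(u,v)$ of $\Ball_U(z)$ is specified by the rank of $v$ among the outneighbors of $z$ and the rank of $u$ among the inneighbors of $v$. We may thus regard the ball as a subset of $[q^{34}]$. For $x\in V$, let $S_{z,x}$ consist of the pairs in this ball that $x$ covers.

For each $z$, apply \cref{lem:cover} to these $n$ sets with $m=q^{34}$, $T=q^{28}$ and $d=\lceil\log_q(4n)\rceil$. Here $d\log m=O(\log n)$. In space $O(\log n)$ we obtain a list $L(z)$ of $O(q^7\log n)\le q^8$ vertices. Every $S_{z,x}$ has fewer than $q^{28}$ pairs outside $\bigcup_{y\in L(z)}S_{z,y}$.

\paragraph{Choosing hubs.}
Now consider all sets $S_{z,y}$ with $z\in Z$ and $y\in L(z)$, as subsets of $U$. A pair $(u,v)$ lies in at most $q^{17}$ balls, and hence in at most $q^{25}$ of these sets. Apply \cref{lem:cover} with $m=n^2$, $T=q^{20}$ and $d=26$. Since $|U|\le Nq^{17}$, it selects $O(Nq^{-2}\log n)\le N/q$ sets. For each selected $S_{z,y}$, add $y$ to $X_1$. Let $U'$ consist of the pairs of $U$ that lie in no selected set.

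\paragraph{Removing high degrees.}
Add to $X_1$ every vertex whose indegree or outdegree in $U'$ exceeds $q^{16}$, and delete its incident pairs. A pair of $B$ is covered by either of its endpoints, so the deleted pairs are covered. The remaining relation enters the next phase with degree bound $q^{16}\le\Delta^{0.95}$. Hence there are $O(\log\log n)$ phases.

\paragraph{Size analysis.}
Assume $R\ge\lambda$. For all $z$ and $x$, the two applications of \cref{lem:cover} give
\[
|S_{z,x}\cap U'|<q^{28}+q^8\cdot q^{20}=2q^{28}.
\]
Since $\Ball_{U'}(z)\subseteq\Ball_U(z)\cap U'$, \cref{lem:hub} implies $|U'|\le3\lambda Nq^{14}\le Nq^{15}$. So the third step adds at most $2N/q$ vertices. A phase adds at most $3N/R^2$ vertices in all, and the total over all phases is at most $N/(3R)$.

\paragraph{Space analysis.}
Each phase uses space $O(\log n)$, given $Z$, $E$ and the relation from the preceding phase. Composing the phases gives the claimed bound.
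\end{proof}

\section{The local step: doubling the shortcuts}

Let $H$ and $X_1$ be as in \cref{lem:global}. This section proves the following lemma.

\begin{lemma}[Doubling]
\label{lem:local}
Given $Z$ and $E$, one can compute a set $X_2\subseteq Z$ and a hereditary relation $E'$ in space $O(\log n\log\log n+\log^2R)$, with the following property. If $E[Z]$ has a walk of at most $R^2$ steps from $u$ to $v$, then $E'[\{u,v\}\cup X_1\cup X_2]$ has a walk from $u$ to $v$. If $R\ge\lambda$, then $|X_2|\le N/(3R)$.
\end{lemma}

\subsection{Pruning a route system}

A \emph{route} is a walk in $E[Z]$ with between $1$ and $R^2$ steps. Its vertices all lie in $Z$. A \emph{route system} is a set of routes with distinct source--sink pairs. Its degree is the degree of the relation formed by these pairs. For a route system $\cF$, let $\Ball_\cF(u)$ consist of the routes that share their sink with some route starting at $u$.

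Let $\cF$ have degree at most $\Delta$. We obtain $\Prune(\cF,\Delta)$ by three rules. The first two are evaluated in the original system $\cF$.
\begin{enumerate}
\item Delete a route from $u$ to $v$ if there is $(a,b)\in B[Z]\setminus H$ such that $a$ lies on some route starting at $u$ and $b$ lies on some route ending at $v$.
\item Delete a route starting at $u$ if one of its vertices lies on at least $P^2\Delta$ routes of $\Ball_\cF(u)$.
\item Call a vertex \emph{crowded} if it is the source of more than $P^6\sqrt\Delta$ surviving routes, or the sink of more than $P^6\sqrt\Delta$ surviving routes. Delete all routes with a crowded endpoint.
\end{enumerate}
The result has degree at most $P^6\sqrt\Delta$. The \emph{hubs} of this operation are the crowded vertices and the vertices that lie on at least $P^2\Delta$ routes of $\cF$.

\begin{lemma}[Pruning creates few hubs]
\label{lem:prune}
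If $R\ge\lambda$, the operation has at most $3N/P$ hubs.
\end{lemma}

\begin{proof}
There are at most $N\Delta$ routes, each with at most $R^2+1\le P$ vertices. So at most $N/P$ vertices lie on $P^2\Delta$ or more routes. Let $\cF'$ be the set of routes that survive rules 1 and 2. We show that $|\cF'|\le NP^5\sqrt\Delta$, which leaves at most $2N/P$ crowded vertices. Assume that $\cF'$ is nonempty.

\paragraph{A common witness.}
Expand each route of $\cF'$ into a walk in $G$ by replacing its steps with witnesses for $E$. By \cref{lem:star}, these walks contain a star of density at least $|\cF'|/(2\lambda N)$. Its center consists of at most $R^2$ witnesses. One of them, say $Q$, meets at least an $R^{-2}$ fraction of the star. Let $\mathcal S$ be the set of routes in the star whose expansions meet $Q$. Its density is at least $|\cF'|/(2\lambda R^2N)$.

For each $\rho\in\mathcal S$, choose a step $(a_\rho,b_\rho)$ whose witness meets $Q$, and a position $c(\rho)$ on $Q$ of a common vertex. If $c(\rho)\le c(\rho')$, we can go from $a_\rho$ to $Q$, then along $Q$, and then to $b_{\rho'}$. Each of the three parts lies within one witness. Therefore
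\begin{equation}
\label{eq:cross}
c(\rho)\le c(\rho')\quad\Longrightarrow\quad(a_\rho,b_{\rho'})\in E^3=B.
\end{equation}

\paragraph{Each endpoint uses few steps to meet $Q$.}
Fix a source $u$, and let $\rho_0\in\mathcal S$ minimize $c$ among the routes starting at $u$. For every $\rho\in\mathcal S$ starting at $u$, \eqref{eq:cross} gives $(a_{\rho_0},b_\rho)\in B$. This pair is in $H$, because $\rho$ survived rule 1. Hence $b_\rho$ takes at most $P$ values on these routes.

Fix a sink $v$, and let $\rho_1\in\mathcal S$ maximize $c$ among the routes ending at $v$. For every $\rho\in\mathcal S$ ending at $v$, the pairs $(a_\rho,b_{\rho_1})$ and $(a_\rho,b_\rho)$ are in $B$. Both are in $H$, again by rule 1. Hence $a_\rho$ takes at most $P$ values on these routes, and $b_\rho$ takes at most $P^2$ values.

\paragraph{A congested vertex.}
Partition $\mathcal S$ according to $b_\rho$. Each source and each sink occurs in at most $P^2$ parts. Some part, with common vertex $b$, therefore has density at least
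\[
\delta=\frac{|\cF'|}{2\lambda R^2P^2N}.
\]
Take a $\delta$-core of this part and a route $\rho$ in it, with source $u$. The core joins $u$ to at least $\delta$ sinks, each of which ends at least $\delta$ of its routes. Thus $b$ lies on $\rho$ and on at least $\delta^2$ routes of $\Ball_\cF(u)$. Since $\rho$ survived rule 2, we have $\delta<P\sqrt\Delta$. As $2\lambda R^2\le P^2$, this gives $|\cF'|\le NP^5\sqrt\Delta$.
\end{proof}

\subsection{The construction}
\label{sec:construction}

For a route system $\cF$, the system $\Sq(\cF)$ contains one route for each pair $(u,v)$ joined by a concatenation of two routes of $\cF$. It keeps the concatenation whose middle vertex is smallest. Let $J=2\log R$, and let $\cF_0$ consist of the one-step routes in $E\cap H$. For $0\le j<J$, define
\[
\cF_{j+1}=\Prune\bigl(\Prune(\Sq(\cF_j),P^{36}),P^{24}\bigr).
\]
Every route of $\cF_j$ has $2^j\le R^2$ steps. By induction $\cF_j$ has degree at most $P^{18}$, because the three operations give the bounds $P^{36}$, $P^{24}$ and $P^{18}$ in turn. Counting the intermediate ones, we have defined $3J+1$ route systems.

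Let $X_2$ consist of the hubs of all $2J$ pruning operations. If $R\ge\lambda$, \cref{lem:prune} gives $|X_2|\le6JN/P\le N/(3R)$.

Define a relation $\Gamma$ by putting $(x,y)\in\Gamma$ in either of two cases:
\begin{itemize}
\item $(x,y)\in E^6$;
\item a route in one of the $3J+1$ systems has vertices $a,b$, with $a$ no later than $b$, such that $(x,a)\in E$ and $(b,y)\in E$.
\end{itemize}
This relation is hereditary. Pairs of the first kind have witnesses for $E^6$. For a pair of the second kind, concatenate the witnesses of $(x,a)$, of the steps from $a$ to $b$, and of $(b,y)$. Two vertices in order on the same witness form a pair in $E$. Two vertices in order on different witnesses form a pair of the second kind. We set $E'=\Gamma^{2J+4}$, which is hereditary as well.

Call $(u,v)$ \emph{$j$-linked} if there are $x_1,\ldots,x_k\in X_1\cup X_2$, with $k\ge1$, such that
\[
(u,x_1),(x_k,v)\in\Gamma^{j+2}
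\qquad\text{and}\qquad
(x_i,x_{i+1})\in\Gamma^{2j+4}\quad(1\le i<k).
\]

\begin{lemma}[Walks are preserved]
\label{lem:link}
Let $0\le j\le J$. If $E[Z]$ has a walk of exactly $2^j$ steps from $u$ to $v$, then $\cF_j$ has a route from $u$ to $v$ or $(u,v)$ is $j$-linked.
\end{lemma}

\begin{proof}
For $j=0$, a pair in $E[Z]\setminus H$ is covered by a vertex of $X_1$, and $B^2\subseteq\Gamma$.

For the induction step, split a walk of $2^{j+1}$ steps in half. If the endpoints of both halves are $j$-linked, concatenate the two sequences. The new gap lies in $\Gamma^{2j+4}$. If only one half is $j$-linked, the other half has a route, so its endpoints form a pair in $\Gamma$. This extends one end gap by a single $\Gamma$-step. In both cases $(u,v)$ is $(j+1)$-linked.

In the remaining case both halves have routes, so $\Sq(\cF_j)$ has a route from $u$ to $v$. We are done unless it is deleted. If rule 2 or 3 deletes it, the route contains some $x\in X_2$, and $(u,x),(x,v)\in\Gamma$. If rule 1 deletes it because of a pair $(a,b)$, then $(u,a),(b,v)\in\Gamma$ and some $x\in X_1$ covers $(a,b)$. Hence $(u,x),(x,v)\in\Gamma^2$.
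\end{proof}

\subsection{Evaluating the route systems}

Storing a vertex at each of the $3J$ levels would cost $\Theta(\log R\log n)$ bits, which is too much. We use ports instead, as in the rotation maps of \cite{RVW02}. The \emph{out-ports} of a vertex number the routes that start there, consecutively from $1$. Its \emph{in-ports} number the routes that end there. A port takes $O(\log R)$ bits, and so does a position on a route or the index of a bit in a vertex name.

\begin{lemma}[Access to routes]
\label{lem:access}
Given one of the $3J+1$ systems, a vertex, a port and a position, one can determine whether the port exists and compute the vertex at that position of its route. With oracle access to $Z$ and $E$, this takes space $O(\log n\log\log n+\log^2R)$.
\end{lemma}

\begin{proof}
Write vertex names with $r=\lceil\log n\rceil$ bits. Let $\F$ be a prime field with $2r+2\le|\F|\le4r+4$. All levels share two registers: a \emph{cursor}, which holds a vertex of $Z$, and a vector $\tau\in\F^{2r}$. For each system we implement two procedures.
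\begin{itemize}
\item $\Move$ takes an in-port or out-port at the cursor. It moves the cursor to the other end of the route and returns the port of the route at that end.
\item $\Read$ takes a port at the cursor, a position and a bit index. It returns that bit of the vertex at that position, and leaves the cursor where it was.
\end{itemize}
Both procedures report a missing port without moving the cursor. Both work for any initial value of $\tau$ and restore it. A call to $\Move$ is undone by calling $\Move$ on the returned port.

For $\cF_0$, order the ports by the name of the other endpoint. The procedures then need $O(\log n)$ temporary bits and queries to $E$ and $H$. Now suppose that the procedures are available for a system $\cF$, and let $\cF^+$ be the next system.

\paragraph{Short addresses.}
A \emph{short address} consists of a constant number of ports of $\cF$, to be followed from the cursor, and a position on the last route. It takes $O(\log R)$ bits. We can obtain any bit of the addressed vertex by moving along the ports, calling $\Read$, and undoing the moves. In particular, we can compare two addressed vertices while storing $O(\log R)$ bits.

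\paragraph{Testing a pair.}
Rule 1 asks whether $(a,b)\in B[Z]\setminus H$ for two addressed vertices. Let $f:\{0,1\}^{2r}\to\{0,1\}$ be the indicator of this relation, and let $\widehat f$ be its multilinear extension over $\F$. Let $y$ be the concatenation of the names of $a$ and $b$. The polynomial $\omega\mapsto\widehat f(\omega\tau+y)$ has degree at most $2r<|\F|-1$. Summing over the nonzero field elements cancels every nonconstant term, so
\begin{equation}
\label{eq:cm}
f(y)=-\sum_{\omega\in\F\setminus\{0\}}\widehat f(\omega\tau+y).
\end{equation}
This is the identity of \cite{CM24}. For each $\omega$, multiply $\tau$ by $\omega$ in place. Obtain the bits of $y$ one at a time and add each to its coordinate of $\tau$. Evaluate $\widehat f$ on the register and add the result to an accumulator. Then subtract the bits of $y$ in the same way and divide by $\omega$.

The calls that supply a bit restore $\tau$, so they do not disturb this computation. During those calls we store only the addresses, return ports, $\omega$, a coordinate index and the accumulator. To evaluate $\widehat f$, sum over all points of $\{0,1\}^{2r}$ and query $f$ at each one. This takes space $O(\log n\log\log n)$ by \cref{lem:global}. It makes no call to $\Move$ or $\Read$.

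\paragraph{The procedures for $\cF^+$.}
A route of $\cF^+$ consists of one or two routes of $\cF$. At either endpoint it is described by a \emph{code} of one or two ports of $\cF$. Following a code and recording the returned ports gives the code at the other endpoint. Call a code \emph{valid} if it describes a route of $\cF^+$. A code at the sink is tested by moving to the source and returning afterwards.

For squaring, validity is tested by enumerating the other codes at the source and comparing their sinks and middle vertices. For rule 1, we enumerate short addresses for $a$ and $b$ and use \eqref{eq:cm}. For rule 2, we enumerate the vertices of the route, and for each one count the routes in the ball that contain it. For rule 3, we count the routes at each endpoint that survive rules 1 and 2. Every test uses a constant number of ports, positions and counters, each of $O(\log R)$ bits.

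Number the ports of $\cF^+$ in the lexicographic order of the valid codes. To implement $\Move$, enumerate codes until the requested valid one is found, and follow it. Then find the rank of the resulting code among the valid codes at the other end. To implement $\Read$, find the code and use the corresponding short address.

\paragraph{Space analysis.}
A procedure stores $O(\log R)$ bits while a procedure of the preceding system runs. There are $3J=O(\log R)$ levels, so the suspended calls occupy $O(\log^2R)$ bits. The shared registers, the procedures for $\cF_0$ and the evaluation of $\widehat f$ occupy $O(\log n\log\log n)$ bits, and this amount is paid only once. The requested vertex is assembled from $r$ calls to $\Read$.
\end{proof}

\begin{proof}[Proof of \cref{lem:local}]
\Cref{sec:construction} gives the bound on $|X_2|$ and shows that $E'$ is hereditary. Since $E$ is reflexive, a walk of at most $R^2$ steps can be padded to exactly $2^J$ steps. Either outcome of \cref{lem:link} then gives the required walk in $E'$.

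Given the algorithm of \cref{lem:access}, both $X_2$ and $\Gamma$ can be computed from their definitions with $O(\log n)$ further bits. Savitch's recursion computes $E'=\Gamma^{2J+4}$ with $O(\log n\log J)=O(\log n\log\log n)$ further bits.
\end{proof}

\section{Proof of \texorpdfstring{\cref{thm:main}}{the main theorem}}

Assume $s\ne t$. A \emph{skeleton} is a pair $(Z,E)$ with $s,t\in Z\subseteq V$ and $E$ hereditary. It is \emph{complete} if $E[Z]$ has a walk from $s$ to $t$.

\begin{lemma}[One stage]
\label{lem:stage}
Let $R$ be a power of two with $\log^2n\le R\le n^{O(1)}$. Given a skeleton $(Z,E)$ and a seed $\sigma$ of $O(\log n)$ bits, one can compute a skeleton $(Z',E')$ in space $O(\log n\log\log n+\log^2R)$, such that:
\begin{enumerate}
\item if $(Z,E)$ is complete, then $(Z',E')$ is complete for some $\sigma$;
\item if $R\ge\lambda$, then $|Z'|\le|Z|/R+2$ for every $\sigma$.
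\end{enumerate}
\end{lemma}

\begin{proof}
Take $X_1,X_2,E'$ from \cref{lem:global,lem:local}. Apply \cref{lem:hit} with $m=M=n$, giving weight $R^{-2}$ to each vertex of $Z$ and weight zero to the others. Replace $Y_\sigma$ by the empty set if it has more than $N/(3R)$ elements. Set
\[
Z'=\{s,t\}\cup X_1\cup X_2\cup Y_\sigma.
\]
The space bound and the second claim follow immediately.

For the first claim, take a simple path from $s$ to $t$ in $E[Z]$. Any $R^2$ consecutive vertices on it have weight $1$. So some $Y_\sigma$ of size $O(NR^{-2}\log n)\le N/(3R)$ intersects every such set. The vertices of $Y_\sigma$ cut the path into pieces of at most $R^2$ steps, each with both endpoints in $Z'$. By \cref{lem:local}, each piece can be replaced by a walk in $E'[Z']$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Let $Z_0=V$, and let $E_0$ consist of the edges of $G$ and all pairs $(x,x)$. This skeleton is complete exactly when $t$ is reachable from $s$.

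\paragraph{The algorithm.}
Start with a power of two $R$ such that $\log R=\Theta(\sqrt{\log n\log\log n})$. Put $K=\lceil\log n/\log R\rceil+1$. Each sequence of $K$ seeds defines skeletons $(Z_1,E_1),\ldots,(Z_K,E_K)$ through \cref{lem:stage}. Enumerate all these sequences. If $Z_K=\{s,t\}$ for every sequence, stop, and accept exactly when $(s,t)\in E_K$ for some sequence. Otherwise replace $R$ by $R^2$, recompute $K$, and repeat.

\paragraph{Correctness.}
Every $E_K$ is hereditary, so the algorithm accepts only if $G$ has a walk from $s$ to $t$. Conversely, if $t$ is reachable from $s$, some sequence makes $(Z_K,E_K)$ complete. When the algorithm stops, this sequence has $Z_K=\{s,t\}$, and hence $(s,t)\in E_K$.

If $R\ge\lambda$, every sequence satisfies
\[
|Z_K|\le\frac n{R^K}+\frac{2R}{R-1}<3.
\]
So the algorithm stops no later than the first value $R\ge\lambda$.

\paragraph{Space analysis.}
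Since $\lambda=(h\log n)^{O(1)}$ and $h\le n+1$, every value of $R$ that is tried is at most $n^{O(1)}$ and satisfies
\[
\Omega\bigl(\sqrt{\log n\log\log n}\bigr)\le\log R\le O\bigl(\sqrt{\log n\log\log n}+\log h\bigr).
\]
The seeds occupy $O(K\log n)$ bits. Each stage answers its oracle queries by running the preceding stage on separate workspace. The total space is therefore
\[
O\!\left(\frac{\log n}{\log R}\bigl(\log n\log\log n+\log^2R\bigr)\right)
=O\!\left(\log^{3/2}n\,\sqrt{\log\log n}+\log n\log h\right).\qedhere
\]
\end{proof}

\appendix
\section{Weighted hitting sets}
\label{app:hit}

We use the hitting property of expander walks \cite{AKS87,HLW06}. From $k+O(\ell)$ uniform bits, one can compute $\ell$ strings of length $k$ in space $O(k+\ell)$. Each string is uniform. For every set of density at least $1/2$, the probability that all $\ell$ strings avoid it is at most $(3/4)^\ell$.

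\begin{proof}[Proof of \cref{lem:hit}]
Reserve one seed for the empty set. It handles the empty collection, so we may assume $\Pi\ge1$. Let $M'$ be a power of two with $M\le M'<2M$. Choose $g:[M]\to\{0,\ldots,M'-1\}$ from a pairwise independent family with seed length $O(\log(2M))$, and keep $x$ if $g(x)<2p(x)M'$.

The expected number of kept elements is at most $2\Pi+1\le3\Pi$. Consider a set of weight at least $1$. Either one of its elements is always kept, or the expected number of its kept elements is at least $2$. By Chebyshev's inequality, the set is missed with probability at most $1/2$.

Generate $\ell=O(\log m)$ such functions by an expander walk, and let $Y_\sigma$ be the union of the kept sets. Choose $\ell$ so that $(3/4)^\ell\le1/(4m)$. With probability at least $3/4$, the union intersects every set in the collection. By Markov's inequality, its size is at most $6\Pi\ell$ with probability at least $1/2$. Some seed has both properties.
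\end{proof}

\end{document}
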